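# An invariance principle for random paths with limited local time in five or more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We condition a Brownian motion in $\mathbb R^d$, or a simple random walk on $\mathbb Z^d$, to have spent at most $f(s)$ units of time in every unit ball (or at every site) by time $s$, for all $s\le t$. Here $f$ is nondecreasing, $d\ge5$, and $d\,f(0)$ exceeds a universal constant. We show that the conditioned laws converge as $t\to\infty$, that the limit is transient, and that the path rescales to Brownian motion. These results follow from a criterion which involves only paths of bounded length and applies to general local self-repulsions, not only to pair interactions. The proof uses no lace expansion. It rests on an entropy power inequality.

**Résumé.** En dimension $d\ge5$, on conditionne un mouvement brownien ou une marche aléatoire à avoir partout un temps d'occupation majoré par une fonction croissante $f$. Lorsque $d\,f(0)$ dépasse une constante universelle, les lois conditionnées convergent, leur limite est transiente, et un principe d'invariance a lieu. La preuve s'applique à des répulsions locales générales et n'utilise pas de développement en lacets.

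## 1 Introduction

A random path which may not linger anywhere is a simple model of a polymer. Benjamini and Berestycki studied it on the line, limiting the local time either at the origin [2] or at all points at once [3]. In the second case the path escapes at linear speed. In this paper we impose the constraint at all points in high dimension, and show that the path is then diffusive.

We treat two settings together.

* In the *Brownian case*, $X$ is a standard Brownian motion in $\mathbb R^d$, and $L_{a,b}(x)=\int_a^b\mathbf 1_{\{|X_s-x|<1\}}\,ds$.
* In the *lattice case*, $X$ is a simple random walk on $\mathbb Z^d$, times are integers, and $L_{a,b}(x)=\#\{s\in(a,b]:X_s=x\}$.

Let $\mathbb W$ be the law of $X$ and $(\mathcal F_s)$ its filtration. Given a positive nondecreasing function $f$, put
$$\mathcal K_t=\{L_{0,s}(x)\le f(s)\text{ for all }x\text{ and all }s\le t\},\qquad \mathbb W_t=\mathbb W(\,\cdot\mid\mathcal K_t).$$
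In the lattice case we assume $f\ge1$.

**Theorem 1.** *There is a universal constant $K_0$ such that the following holds if $d\ge5$ and $d\,f(0)\ge K_0$.*

*(i) The measures $\mathbb W_t$ converge to a measure $\mathbb P$. The total variation distance between $\mathbb W_t$ and $\mathbb P$ on $\mathcal F_s$ is at most $C(t-s)^{-1/4}$ for $s<t$. Moreover $|X_t|\to\infty$, $\mathbb P$-almost surely.*

*(ii) There is $\sigma>0$ such that, both under $\mathbb W_t$ and under $\mathbb P$, the process $(X_{st}/\sqrt t)_{0\le s\le1}$ converges weakly to $\sigma B$, where $B$ is a standard Brownian motion. Also $\mathbb W_t[|X_t|^2]\sim d\sigma^2t$. If $f(t)\to\infty$, then $\sigma$ has the same value as under $\mathbb W$.*

*(iii) If $f$ is constant, there are constants $A>0$ and $\lambda$ such that $\mathbb W(\mathcal K_t)=Ae^{-\lambda t}\big(1+O(t^{-1/4})\big)$.*

In particular, consider the walk on $\mathbb Z^d$ conditioned to visit no site more than $K$ times. The theorem covers all but finitely many pairs of integers $(d,K)$ with $d\ge5$ and $K\ge1$. It also covers Brownian motion conditioned to spend at most one unit of time in each unit ball, in all sufficiently high dimensions.

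Theorem 1 is a case of a general criterion (Theorem 2). In dimension five or more, any local self-repulsion which is unlikely to be felt within a certain universal time produces a Brownian scaling limit.

The proof has two halves. Cut the path at some time. Because the interaction is repulsive, the law of the path is at most a constant times the law of two independent pieces. If this constant is always close to $1$, the displacement is dominated by a sum of independent vectors, and such a sum spreads diffusively *whatever the laws of its terms*. Conversely, in dimension at least five, a path which spreads almost diffusively rarely meets its distant past, so the constant is close to $1$. These two implications feed an induction on the length.

Two limitations should be stated. We prove nothing for $d=2,3,4$, where diffusive behaviour is expected to fail for constant $f$. We also need the lower bound on $d\,f(0)$, and our $K_0$ is very large. The usual universality hypothesis suggests that this bound is superfluous.

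**Conjecture 1.** Theorem 1 holds for every $d\ge5$ without the assumption $d\,f(0)\ge K_0$.

**Discussion and relation to previous works.** For the constraint at a single point, Kolb and Savov [12] described the limit process in the transient regime of [2] and proved the conjectures made there for a class of functions $f$. The analysis of the constraint at all points in [3] uses the Ray–Knight theorem and regeneration levels of a one-dimensional path. For $d\ge2$, Smirnova [16] proved sub-ballisticity for a class of self-repelling polymers. We are not aware of a previous scaling limit for the models of Theorem 1, apart from the self-avoiding walk, which is the lattice case $f\equiv1$.

For *pair* interactions, diffusive behaviour above four dimensions is classical. It is due to Brydges and Spencer [6] for the weakly self-avoiding walk, to Slade [15] for the self-avoiding walk in high dimension, and to Hara and Slade [11] for all $d\ge5$. Lawler [13] constructed the infinite walk in high dimension. See [1, 5] for models in continuous space. All these works use the lace expansion. Our theorems recover the scaling limits of [6, 15] and the infinite walk of [13], but not the range of dimensions of [11].

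Duminil-Copin and Panis [8], and Duminil-Copin, Markar, Panis and Slade [7], recently developed an approach without the lace expansion. It also combines a bootstrap with random walk estimates. It controls the two-point function and the susceptibility, and in [7] the correlation length exponent is located in a small interval around $1/2$. To our knowledge, the present argument is the first to reach the invariance principle without an expansion, even for the weakly self-avoiding walk.

The spreading inequality we use in $\mathbb R^d$ is due to Bobkov and Chistyakov [4]. Its lattice version is proved by the level-set method of Halász [10]. Inductions on scales have been used for other self-interacting walks, for instance by Elboim and Kozma [9].

**Organization of the paper.** Section 2 states the general criterion and gives the estimates on sums of independent vectors. Section 3 carries out the induction, derives a decoupling estimate from it, and proves Theorems 1 and 2. Section 4 applies the criterion to soft penalties.

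## 2 Preliminaries

### 2.1 Repulsive weights

In the Brownian case we multiply space by $\sqrt d/2$ and time by $d/4$. The balls in the definition of $L$ then have radius $\sqrt d/2$, and the hypothesis of Theorem 1 becomes $f\ge K_0/4$. We keep this normalisation from now on.

Two times $s,t$ are *in contact* if $|X_s-X_t|\le\sqrt d$ in the Brownian case, and if $X_s=X_t$ in the lattice case. For $a\le b\le c$, let $\mathcal C_\ell=\mathcal C_\ell(a,b,c)$ be the event that some $s\in[a,b]$ and $t\in[b,c]$ with $t-s\ge\ell$ are in contact. In the lattice case, intervals consist of their integer points.

A *repulsion* is a family of $[0,1]$-valued random variables $w_{a,b}$ and $\psi_{a,b,c}$, indexed by times $a\le b\le c$, with the following properties.

* **(R1)** $w_{a,b}$ and $\psi_{a,b,c}$ are functions of the increments of $X$ on $[a,b]$ and $[a,c]$ respectively. The weight $w_{a,b}$ is invariant under permutations and sign changes of the coordinates.
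* **(R2)** $w_{a,c}=w_{a,b}\,w_{b,c}\,\psi_{a,b,c}$.
* **(R3)** For each integer $\ell\ge1$, we have $\psi_{a,b,c}=\psi_{a\vee(b-\ell),\,b,\,c\wedge(b+\ell)}$ outside $\mathcal C_\ell$.
* **(R4)** For each integer $h$, the weight $w_{t,t+h}$, viewed as a function of $(X_{t+s}-X_t)_{s\le h}$, converges pointwise as $t\to\infty$.

The repulsion is *homogeneous* if $w_{t,t+h}$, viewed in this way, does not depend on $t$, for any length $h$. Put $Z_{a,b}=\mathbb W[w_{a,b}]$. Let $P_{a,b}$ be the law of the increments on $[a,b]$ under the measure $w_{a,b}\mathbb W/Z_{a,b}$.

**Theorem 2.** *There are universal constants $\delta>0$ and $\tau<\infty$ with the following property. Let $d\ge5$, and consider a repulsion such that*
$$Z_{a,b}\ge1-\delta\qquad\text{whenever }b-a\le\tau.\tag{1}$$
*Then (i) and (ii) of Theorem 1 hold with $\mathbb W_t=P_{0,t}$. The constant $\sigma$ has its free value if the limits in (R4) equal $1$. If the repulsion is homogeneous, (iii) holds for $Z_{0,t}$.*

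We write $\|\cdot\|$ for the total mass of the absolute value of a signed measure. Let $Q_{a,b,c}=P_{a,b}\otimes P_{b,c}$ be the law of two independent pieces joined at time $b$. By (R2),
$$P_{a,c}=\frac{\psi_{a,b,c}}{q}\,Q_{a,b,c},\qquad q=q(a,b,c):=\frac{Z_{a,c}}{Z_{a,b}Z_{b,c}}=Q_{a,b,c}[\psi_{a,b,c}].$$
Since $0\le\psi\le1$, it follows that
$$P_{a,c}\le q^{-1}Q_{a,b,c},\qquad \|P_{a,c}-Q_{a,b,c}\|\le2(1-q).\tag{2}$$
In the same way, (1) gives $P_{a,b}\le(1-\delta)^{-1}\mathbb W$ and $\|P_{a,b}-\mathbb W\|\le2\delta$ when $b-a\le\tau$.

Numbered constants are universal. Constants denoted by $C$ or $c$ may depend on $d$ and change from line to line.

### 2.2 Sums of independent vectors

In the Brownian case, put $D=d$ and $Y_{a,b}=X_b-X_a$. In the lattice case, put $D=5$ and $Y_{a,b}=\Pi(X_b-X_a)$, where $\Pi:\mathbb Z^d\to\mathbb Z^5$ is the linear map sending $e_i$ to $e_j$ when $i\equiv j\pmod 5$.

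For a random vector $Y$, let $M(Y)$ be the essential supremum of its density if it takes values in $\mathbb R^d$, and its largest atom if it takes values in $\mathbb Z^5$.

On the torus $(\mathbb R/2\pi\mathbb Z)^5$, let $r(\xi)$ be the $\ell^\infty$ distance from $\xi$ to the set $\{0,(\pi,\dots,\pi)\}$. Call a $\mathbb Z^5$-valued vector *regular* if the sum of its coordinates has nonrandom parity, and its characteristic function $\phi$ satisfies $|\phi(\xi)|\le1/2$ whenever $r(\xi)\ge1$.

**Lemma 1.** *There is $C_1\ge e$ with the following property. Let $k\ge2$, and let $Y_1,\dots,Y_k$ be independent, either in $\mathbb R^d$ with bounded densities, or in $\mathbb Z^5$ and regular. Then*
$$M(Y_1+\dots+Y_k)\le(C_1/k)^{D/2}\max_iM(Y_i).$$

*Proof.* In $\mathbb R^d$ this follows from the entropy power inequality of order infinity [4], which states that
$$M(Y_1+\dots+Y_k)^{-2/d}\ge e^{-1}\sum_iM(Y_i)^{-2/d}.$$

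In $\mathbb Z^5$, we integrate against the normalised Haar measure of the torus, denoted $|\cdot|$. By Fourier inversion and Hölder's inequality, it suffices to bound $\int|\phi|^k$ by a universal multiple of $k^{-5/2}M(Y)$ for one regular $Y$.

Let $u=1-|\phi|^2$. If $Y'$ is an independent copy of $Y$, then $u(\xi)=2E\sin^2(\xi\cdot(Y-Y')/2)$. Hence $u(j\xi)\le j^2u(\xi)$ for integers $j$. For $0<s\le1/2$, regularity shows that $\{u\le s\}$ is the disjoint union of
$$T_s=\{\xi\in(-1,1)^5:u(\xi)\le s\}$$
and its translate by $(\pi,\dots,\pi)$.

Let $j=\lfloor(2s)^{-1/2}\rfloor$ and $\xi\in T_s$. Then $u(i\xi)\le1/2$ for all $i\le j$. If $i<j$ and $i\xi\in(-1,1)^5$, then $(i+1)\xi$ lies in $(-2,2)^5$, so it is at distance more than $1$ from $(\pi,\dots,\pi)$. It must therefore lie in $(-1,1)^5$. By induction $jT_s\subset T_{1/2}$. Since $j\ge(8s)^{-1/2}$ and $\int|\phi|^2=\sum_yP(Y=y)^2\le M(Y)$, we obtain
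$$|\{u\le s\}|\le(8s)^{5/2}\,|\{u\le1/2\}|\le2(8s)^{5/2}M(Y).$$
Consequently
$$\int|\phi|^k\le\int_0^\infty\frac k2e^{-ks/2}\,\big|\{u\le s\wedge\tfrac12\}\big|\,ds+2^{-(k-2)/2}\int|\phi|^2,$$
and the right-hand side is at most a universal multiple of $k^{-5/2}M(Y)$. ∎

**Lemma 2.** *There is $C_2$ such that, under $\mathbb W$, we have $M(Y_{0,n})\le\frac12(C_2n^{-1/2})^D$ for all $n\ge1$. In the lattice case, the characteristic function of $Y_{0,100}$ has modulus at most $0.01$ on $\{r\ge1\}$.*

*Proof.* The Brownian case is immediate. In the lattice case, one step of $\Pi X$ has characteristic function $\sum_jp_j\cos\xi_j$, where $\sum_jp_j=1$ and $p_j\ge\lfloor d/5\rfloor/d\ge1/9$. Its modulus is at most $1-(1-\cos r(\xi))/9$. Both claims follow, the first by Fourier inversion. ∎

## 3 Proof of the main result

### 3.1 Preliminary estimates

Fix
$$k=\big\lceil(4\sqrt{C_1})^{100}\big\rceil,\qquad\eta=\frac1{10k},\qquad\delta=\frac\eta{16}.$$
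We take for $\tau$ an even integer such that
$$\tau\ge400k,\qquad21C_2(\tau/6)^{-0.49}\le1,\qquad C_3(\tau/2)^{-1/4}\le\eta/4.\tag{3}$$
The constant $C_3$ is defined in Lemma 4 and depends only on $C_2$.

Consider a repulsion satisfying (1). For $T\ge\tau$, let $H(T)$ be the statement
$$Z_{a,c}\ge(1-\eta)Z_{a,b}Z_{b,c}\qquad\text{whenever }a\le b\le c\le a+T.$$
Together with (1), it implies that $Z_{a,c}>0$ for $c-a\le T$.

Assume $H(T)$, and cut an interval $[a,c]$ of length at most $T$ at times $a=t_0\le\dots\le t_j=c$, with $j\le k$. Since $\big((1-\eta)(1-\delta)\big)^{-k}\le2$, repeated use of (2) gives
$$P_{a,c}\le2\,P_{t_0,t_1}\otimes\dots\otimes P_{t_{j-1},t_j}.\tag{4}$$
The same bound holds if factors of length at most $\tau$ are replaced by $\mathbb W$. In particular, under $P_{a,c}$, the law of the increments on a subinterval $[u,v]$ is at most $2P_{u,v}$.

We first show that $H(T)$ forces the path to spread almost diffusively.

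**Lemma 3.** *Assume $H(T)$. If $n=b-a\in[1,T]$, then under $P_{a,b}$,*
$$M(Y_{a,b})\le(C_2n^{-0.49})^D.$$

*Proof.* For $n\le\tau$ this follows from Lemma 2 and $P_{a,b}\le2\mathbb W$. For $n>\tau$ we use induction on $\lceil n\rceil$. Cut $[a,b]$ into $k$ pieces with lengths in $[n/(2k),2n/k]$. These lengths are at least $200$.

In the lattice case, $Y_{u,v}$ is regular under $P_{u,v}$ for each piece $[u,v]$. Indeed, by (2), $P_{u,v}$ is within $2\eta+2\delta$ of a law under which the first $100$ steps are free and independent of the rest. By Lemma 2, the characteristic function is then at most $0.01+2\eta+2\delta\le1/2$ in modulus on $\{r\ge1\}$.

In both cases, (4), Lemma 1 and the induction hypothesis give
$$M(Y_{a,b})\le2\Big(\frac{C_1}k\Big)^{D/2}\Big(C_2\Big(\frac n{2k}\Big)^{-0.49}\Big)^D\le2\big(2\sqrt{C_1}\,k^{-0.01}\big)^D\,(C_2n^{-0.49})^D.$$
By the choice of $k$, we have $2\sqrt{C_1}\,k^{-0.01}\le1/2$. ∎

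The assumption $d\ge5$ enters the argument through the next lemma.

**Lemma 4.** *Assume $H(T)$. If $b-a\le T$, $c-b\le T$ and $\ell\ge\tau/2$, then*
$$Q_{a,b,c}(\mathcal C_\ell)\le C_3\,\ell^{-1/4}.$$

*Proof.* For integers $i,j\ge0$ with $b-i\ge a$ and $b+j\le c$, put $u=i\vee j$.

In the lattice case, let $E_{ij}$ be the event $X_{b-i}=X_{b+j}$. Condition on the increments on the side of $b$ with the smaller index, and apply (4) and Lemma 3 on the other side. For $u\ge1$ this gives
$$Q_{a,b,c}(E_{ij})\le2(C_2u^{-0.49})^5.$$

In the Brownian case, let $E_{ij}$ be the event that a time in $[b-i-1,b-i]\cap[a,b]$ is in contact with a time in $[b+j,b+j+1]\cap[b,c]$. On this event,
$$|X_{b+j}-X_{b-i}|\le\sqrt d+R+R',$$
where $R$ and $R'$ are the largest distances from $X_{b-i}$ and from $X_{b+j}$ within the two blocks.

We apply (4) on each side of $b$, at a total cost of a factor $4$. We may thus assume that the two blocks are free and independent of $X_{b+j}-X_{b-i}$, and that this vector has density at most $(C_2u^{-0.49})^d$.

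With $m=\lceil d/2\rceil$ we have $E|B_1|^{2m}=d(d+2)\cdots(d+2m-2)\le(2d)^m$. Doob's inequality therefore bounds the $L^d$ norms of $R$ and $R'$ by $\frac54\sqrt{2d}$. The unit ball has volume at most $(2\pi e/d)^{d/2}$, so
$$Q_{a,b,c}(E_{ij})\le4(C_2u^{-0.49})^d\,(2\pi e/d)^{d/2}\,(5\sqrt d)^d\le4(21C_2u^{-0.49})^d.$$

In both cases, $\mathcal C_\ell$ implies $E_{ij}$ for some pair with $u\ge\ell/3\ge\tau/6$. By (3), and because $d\ge5$, each such event has probability at most $4(21C_2)^5u^{-2.45}$. There are at most $3u$ pairs for each $u$. Summing over $u\ge\ell/3$ proves the lemma, with $C_3$ depending only on $C_2$. ∎

We can now close the induction.

**Lemma 5.** *$H(T)$ holds for every $T\ge\tau$.*

*Proof.* If $c-a\le\tau$, then $q(a,b,c)\ge Z_{a,c}\ge1-\delta$. So $H(\tau)$ holds. Assume $H(T)$.

Suppose first that $b-a\le T$ and $c-b\le T$. Put $Q=Q_{a,b,c}$, $a'=a\vee(b-\tau/2)$ and $c'=c\wedge(b+\tau/2)$. By (R2), $\psi_{a',b,c'}\ge w_{a',c'}$. By (4), the law of the increments on $[a',c']$ under $Q$ is at most $4\mathbb W$. Hence (R3), (1), Lemma 4 and (3) give
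$$1-q(a,b,c)\le Q[1-w_{a',c'}]+Q(\mathcal C_{\tau/2})\le4\delta+\eta/4=\eta/2.\tag{5}$$

Now let $\tau<c-a\le T+1$. If both pieces have length at least $1$, then (5) applies. If $c-b<1$, put $b'=c-1$. Then (5) applies to $(a,b',c)$. Since $Z_{b,c}\le1$ and $Z_{a,b}\le Z_{a,b'}$,
$$Z_{a,c}\ge(1-\eta/2)\,Z_{a,b'}Z_{b',c}\ge(1-\eta/2)(1-\delta)\,Z_{a,b}Z_{b,c}\ge(1-\eta)Z_{a,b}Z_{b,c}.$$
The case $b-a<1$ is symmetric. This proves $H(T+1)$. ∎

From now on, (4) and Lemmas 3 and 4 hold for intervals of any length. A cut changes the law by at most $2\eta$. The next lemma shows that its effect fades away from the cut.

**Lemma 6.** *Let $a\le b\le c$ and $\ell>0$. The joint laws of the increments on $[a,b-\ell]$ and $[b+\ell,c]$ under $P_{a,c}$ and under $Q_{a,b,c}$ differ by at most $C\ell^{-1/4}$.*

*Proof.* The *dependence* of a pair of random variables will mean the distance, in the norm $\|\cdot\|$, between their joint law and the product of their marginals. Changing the joint law by $\varepsilon$ changes the dependence by at most $3\varepsilon$.

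Let $\beta(n)$ be the supremum of the dependence, under $P_{a,c}$, between the increments on $[a,u]$ and those on $[v,c]$. The supremum is over all $a\le u\le v\le c$ with $v-u\ge n$. The function $\beta$ is nonincreasing, and (2) gives $\beta(0)\le6\eta$.

Fix $a\le b\le c$ and an integer $n\ge\tau$. Put $Q=Q_{a,b,c}$, and define
$$\psi'=\psi_{a\vee(b-n),\,b,\,c\wedge(b+n)},\qquad z=Q[\psi'],\qquad P'=\psi'Q/z.$$
By (R3) and Lemmas 4 and 5, we have $z\ge0.9$ and
$$\|P_{a,c}-P'\|\le2Q(\mathcal C_n)/z\le3C_3n^{-1/4}.\tag{6}$$

Let $U,U',V',V$ be the increments on the intersections of $[a,c]$ with
$$(-\infty,b-2n],\qquad[b-n,b],\qquad[b,b+n],\qquad[b+2n,\infty)$$
respectively. Then $\psi'$ is a function of $(U',V')$.

Under $Q$, the pairs $(U,U')$ and $(V',V)$ are independent. Their laws can be written as $\mu\otimes\mu'+\Delta$ and $\nu'\otimes\nu+\Delta'$, where $\mu,\mu',\nu',\nu$ are the four marginals. The signed measures $\Delta$ and $\Delta'$ have zero marginals and norm at most $\beta(n)$.

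Expand the product of these two laws, multiply by $\psi'/z$, and integrate out $(U',V')$. The law of $(U,V)$ under $P'$ is found to be
$$\mu\otimes\nu+z^{-1}\big(\alpha\otimes\nu+\mu\otimes\alpha'+\gamma\big),\tag{7}$$
where
$$\alpha(du)=\int\psi'(u',v')\,\Delta(du,du')\,\nu'(dv'),$$
$$\alpha'(dv)=\int\psi'(u',v')\,\mu'(du')\,\Delta'(dv',dv),$$
$$\gamma(du,dv)=\int\psi'(u',v')\,\Delta(du,du')\,\Delta'(dv',dv),$$
and the integrals are over $u'$ and $v'$.

The measures $\alpha$ and $\alpha'$ have total mass zero and norm at most $\beta(n)$. The measure $\gamma$ has zero marginals and norm at most $\beta(n)^2$. The marginals of (7) are therefore $\mu+\alpha/z$ and $\nu+\alpha'/z$. The first-order terms cancel when we subtract their product, so the dependence of $(U,V)$ under $P'$ equals
$$\|z^{-1}\gamma-z^{-2}\alpha\otimes\alpha'\|\le3\beta(n)^2.$$

Every gap of length at least $4n$ contains an interval $[b-2n,b+2n]$. Using (6) and $3\beta(0)\le18\eta\le1/2$, we conclude that
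$$\beta(4n)\le3\beta(n)^2+9C_3n^{-1/4}\le\tfrac12\beta(n)+9C_3n^{-1/4}.$$
Since $1/2<4^{-1/4}$, iteration gives $\beta(n)\le Cn^{-1/4}$.

Finally, (6) and (7) show that the law of $(U,V)$ under $P_{a,c}$ is within $Cn^{-1/4}$ of $\mu\otimes\nu$, which is its law under $Q$. Take $n=\lfloor\ell/2\rfloor$. For $\ell<2\tau$ the claim is trivial. ∎

It remains to control moments. Put $R_{a,b}=\sup_{s\in[a,b]}|X_s-X_a|$ and $V(a,b)=P_{a,b}[|X_b-X_a|^2]$. By (R1), $X_b-X_a$ is centred under $P_{a,b}$, and its covariance matrix is $V(a,b)/d$ times the identity.

**Lemma 7.** *If $n=b-a$, then $P_{a,b}[R_{a,b}^4]^{1/4}\le C(1\vee n)^{0.51}$.*

*Proof.* For $n\le\tau$, use $P_{a,b}\le2\mathbb W$. For $n>\tau$, cut $[a,b]$ as in Lemma 3. Let $\rho$ be the largest of the corresponding $L^4$ norms for the $k$ pieces.

Under the product law, the sum of the $k$ displacements has fourth moment at most $3k^2\rho^4$. By Doob's inequality, the maximal partial sum has $L^4$ norm at most $\frac43\,3^{1/4}\sqrt k\,\rho$. The maximum of the $k$ variables $R$ attached to the pieces has $L^4$ norm at most $k^{1/4}\rho$. By (4),
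$$P_{a,b}[R_{a,b}^4]^{1/4}\le4\sqrt k\,\rho.$$
Since $k^{0.01}\ge6$, we have $4\sqrt k\,(2/k)^{0.51}\le1$. The bound thus propagates by induction with the same constant $C$. ∎

**Lemma 8.** *There is $\sigma>0$ such that $V(a,a+n)/n\to d\sigma^2$ as $n\to\infty$, uniformly in $a$. If the limits in (R4) equal $1$, then $\sigma$ has its free value.*

*Proof.* We first show that, for $n=c-a\ge1$,
$$|V(a,c)-V(a,b)-V(b,c)|\le Cn^{0.96}.\tag{8}$$
Let $\ell=\sqrt n$. Let $G$ be the squared norm of the sum of the displacements over $[a,b-\ell]$ and $[b+\ell,c]$. Under either $P_{a,c}$ or $Q_{a,b,c}$, (4) and Lemma 7 show that

* replacing $|X_c-X_a|^2$ by $G$ changes the expectation by at most $C(n\ell)^{0.51}$;
* the second moment of $G$ is at most $Cn^{2.04}$.

By Lemma 6 and the Cauchy–Schwarz inequality, the two expectations of $G$ differ by at most $C\ell^{-1/8}n^{1.02}=Cn^{0.9575}$. Since $Q_{a,b,c}[|X_c-X_a|^2]=V(a,b)+V(b,c)$, this proves (8).

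Fix an integer $h\ge1$, and consider an interval made of $N$ consecutive blocks of length $h$. Halve it repeatedly at block boundaries, applying (8) each time. Its variance differs from the sum of the variances of the blocks by at most
$$C\sum_{j:\,2^j\le N}2^j\,(2Nh/2^j)^{0.96}\le CNh^{0.96}.$$

By (R4) and dominated convergence, $v(h)=\lim_{t\to\infty}V(t,t+h)$ exists. One more use of (8), to remove an incomplete last block, gives
$$\limsup_{n\to\infty}\,\sup_a\Big|\frac{V(a,a+n)}n-\frac{v(h)}h\Big|\le Ch^{-0.04}.$$
Thus $V(a,a+n)/n$ converges uniformly in $a$ to a limit $d\sigma^2\ge0$, and
$$|d\sigma^2-v(h)/h|\le Ch^{-0.04}.$$

By Lemma 3, for large $h$, a ball of radius $ch^{0.49}$ carries at most half of the law of $Y_{t,t+h}$. Hence $v(h)/h\ge ch^{-0.02}$. For large $h$ this exceeds $Ch^{-0.04}$, so $\sigma>0$. If the limits in (R4) equal $1$, then $v(h)=\mathbb W[|X_h|^2]$, which gives the last claim. ∎

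### 3.2 Proof of Theorems 2 and 1

*Proof of Theorem 2.*

**Step 1: the limit measure.** Let $s<t\le t'$. By Lemma 6 with a cut at $t$, the measures $P_{0,t}$ and $P_{0,t'}$ differ by at most $C(t-s)^{-1/4}$ on $\mathcal F_s$. Their restrictions to each $\mathcal F_s$ therefore converge in total variation, at the stated rate. The limits are consistent and define $\mathbb P$.

The bound (4) passes to the limit. With Lemma 3, it gives, for every $\rho>0$,
$$\mathbb P\Big(\inf_{s\in[n,n+1]}|X_s|\le\rho\Big)\le C(\rho)\,n^{-2.45}.$$
Here, as in Lemma 4, the increments on $[n,n+1]$ are replaced by free ones. Transience follows from the Borel–Cantelli lemma.

**Step 2: the invariance principle.** Let $P$ denote either $P_{0,t}$ or $\mathbb P$. Put $m=\lfloor t^{1/10}\rfloor$ and $\ell=t^{3/5}$, and let $t_i=it/m$, rounded in the lattice case. Define
$$\tilde Q=P_{t_0,t_1}\otimes\dots\otimes P_{t_{m-1},t_m},$$
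and let $U_i$ be the displacement over $[t_{i-1}+\ell,\,t_i-\ell]$.

Apply Lemma 6 successively at $t_1,\dots,t_m$; for $P=\mathbb P$, do so under $P_{0,t'}$ and let $t'\to\infty$. The laws of $(U_1,\dots,U_m)$ under $P$ and under $\tilde Q$ differ by at most $Cm\ell^{-1/4}=O(t^{-1/20})$.

Under both measures, (4) and Lemma 7 give two further estimates. First, the expected sum of the norms of the displacements over the omitted intervals is at most $Cm\ell^{0.51}=o(\sqrt t)$. Second,
$$t^{-2}\sum_{i=1}^mE\big[R_{t_{i-1},t_i}^4\big]\le Cm\,(t/m)^{2.04}\,t^{-2}\longrightarrow0.\tag{9}$$
Hence, under both measures,
$$t^{-1/2}\sup_{s\le t}\Big|X_s-\sum_{i:\,t_i\le s}U_i\Big|\longrightarrow0\qquad\text{in probability}.$$
It is therefore enough to prove the invariance principle under $\tilde Q$.

Under $\tilde Q$, the vectors $X_{t_i}-X_{t_{i-1}}$ are independent and centred. By Lemma 8, their covariances are $(1+o(1))\,\sigma^2t/m$ times the identity, uniformly in $i$. The bound (9) gives Lyapunov's condition and controls the path inside the blocks. The invariance principle for triangular arrays [14] then yields convergence to $\sigma B$. The statement about the second moment is contained in Lemma 8.

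**Step 3: the partition function.** Suppose that the repulsion is homogeneous, and write $Z_t=Z_{0,t}$ and $q(u,v)=Z_{u+v}/(Z_uZ_v)$. Let $\ell\ge\tau$ be an integer, and let $u,v\ge2\ell$. By (R3) and Lemma 4,
$$q(u,v)=Q_{0,u,u+v}[\psi_{u-\ell,u,u+\ell}]+O(\ell^{-1/4}).$$
By Lemma 6, with cuts at $u-2\ell$ and $u+2\ell$, we may replace this measure by $Q_{u-2\ell,u,u+2\ell}$ with an error of the same order. Using (R3) and Lemma 4 once more, we get
$$q(u,v)=q(2\ell,2\ell)+O(\ell^{-1/4}).$$
So $q(u,v)=q_\infty+O\big((u\wedge v)^{-1/4}\big)$ for some $q_\infty\in[1-\eta,1]$.

The function $g(t)=\log(q_\infty Z_t)$ thus satisfies $g(2t)-2g(t)=O(t^{-1/4})$. Summing along the sequence $2^jt$ gives
$$g(t)=\lim_{j\to\infty}2^{-j}g(2^jt)+O(t^{-1/4}).$$
The function $\log Z_t$ is subadditive, and it is bounded below by $-C(1+t)$ by (1) and Lemma 5. The limit above therefore equals $-\lambda t$ for some finite $\lambda$. This is (iii), with $A=1/q_\infty$. ∎

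*Proof of Theorem 1.* Define
$$w_{a,b}=\mathbf 1\{L_{a,u}(x)\le f(u)\text{ for all }x\text{ and all }u\in[a,b]\},$$
so that $w_{0,t}=\mathbf 1_{\mathcal K_t}$. Let $\psi_{a,b,c}$ be the indicator that $L_{a,u}(x)\le f(u)$ for all $u\in[b,c]$ and all $x$ such that $L_{a,b}(x)>0$ and $L_{b,u}(x)>0$.

Property (R1) is clear. For (R2), if $w_{a,c}=1$, then all three factors equal $1$. Conversely, suppose that $w_{a,b}w_{b,c}=1$, and let $u\in[b,c]$. If $L_{a,b}(x)=0$, then $L_{a,u}(x)=L_{b,u}(x)\le f(u)$. If $L_{b,u}(x)=0$, then $L_{a,u}(x)=L_{a,b}(x)\le f(b)\le f(u)$. The remaining constraints are exactly those in $\psi_{a,b,c}$.

For (R3), let $x$ satisfy $L_{a,b}(x)>0$ and $L_{b,c}(x)>0$. Any two times contributing to the occupation of $x$ are in contact. Outside $\mathcal C_\ell$, all such times in $[a,c]$ therefore lie in $(b-\ell,b+\ell)$. Since $f$ is nondecreasing, the constraints with $u>b+\ell$ follow from the one at $u=b+\ell$. This proves (R3).

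Property (R4) holds because the shifted weights are nondecreasing in $t$. They tend to $1$ if $f\to\infty$, and the repulsion is homogeneous if $f$ is constant.

It remains to check (1), with $K_0=\tau^3/\delta$. If $f\ge\tau$, then $w_{a,b}=1$ whenever $b-a\le\tau$. This covers the Brownian case, where $f\ge K_0/4$ after rescaling.

In the lattice case, if $f(0)<\tau$, then $d\ge\tau^2/\delta$. We have $w_{a,b}=1$ when $X_{a+1},\dots,X_b$ are distinct, and $\mathbb W(X_s=X_t)\le1/(2d)$ for $s<t$. Hence $Z_{a,b}\ge1-\tau^2/d\ge1-\delta$ for $b-a\le\tau$. Theorem 2 now applies. ∎

## 4 Random paths with a soft penalty

The hard constraint can be replaced by an energy. Let $\varphi:[0,\infty)\to[0,\infty]$ satisfy
$$\varphi(0)=0,\qquad\varphi(u+v)\ge\varphi(u)+\varphi(v).$$
In the lattice case it need only be defined on the integers. Put
$$w_{a,b}=\exp\Big(-\sum_x\varphi(L_{a,b}(x))\Big),$$
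with the sum replaced by an integral over $\mathbb R^d$ in the Brownian case.

A quadratic $\varphi$ gives the weakly self-avoiding walk, or the Edwards model with a smoothed interaction. Other examples are $\varphi(u)=u^p$ with $p>1$, and non-convex penalties such as $\varphi(u)=\lfloor u/3\rfloor$.

**Theorem 3.** *Conclusions (i)–(iii) of Theorem 1 hold for $\mathbb W_t=P_{0,t}$ and the partition function $Z_{0,t}$ in each of the following cases.*

*(a) The lattice case, for every $\varphi$ with $\varphi(1)<\infty$, as soon as $d$ exceeds a universal constant.*

*(b) Either case, for every $d\ge5$ and every finite $\varphi$, after multiplying $\varphi$ by a sufficiently small $\beta>0$.*

*Proof.* Let
$$J(x)=\varphi(L_{a,c}(x))-\varphi(L_{a,b}(x))-\varphi(L_{b,c}(x)),$$
with $J(x)=0$ if one of the last two terms is infinite. Put $\psi_{a,b,c}=\exp(-\sum_xJ(x))$, again with an integral in the Brownian case.

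Superadditivity gives $J\ge0$, and (R1), (R2) and (R4) are immediate. Moreover, $J(x)=0$ unless both $L_{a,b}(x)$ and $L_{b,c}(x)$ are positive, so (R3) follows as in the proof of Theorem 1. We thus have a homogeneous repulsion, and only (1) needs checking.

In case (a), replace $\varphi(u)$ by $\varphi(u)-u\varphi(1)$. This function is nonnegative and superadditive on the integers. The replacement leaves $P_{0,t}$ unchanged and multiplies $Z_{0,t}$ by $e^{t\varphi(1)}$. Paths without repeated sites now have weight $1$, so $Z_{a,b}\ge1-\tau^2/d$ for $b-a\le\tau$. Thus (1) holds when $d\ge\tau^2/\delta$.

In case (b), note that $\varphi$ is nondecreasing. For $b-a\le\tau$, the energy is therefore at most $\beta\varphi(\tau)$ times the cardinality, or the volume, of $\{x:L_{a,b}(x)>0\}$. The mean of this quantity under $\mathbb W$ is bounded by a constant depending only on $d$. By Jensen's inequality, $Z_{a,b}\ge\exp(-C\beta\varphi(\tau))$, and (1) holds for small $\beta$. ∎
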